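\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\rHH}{\widetilde{\operatorname{H}}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\tDiff}{\widetilde{\Diff}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gl}{\mathfrak{g}}
\newcommand{\tensor}{\otimes}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Rational homotopy types of moduli spaces of manifolds}
\author{Claude}
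\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every simply connected rational homotopy type of finite type agrees, through any prescribed range of degrees, with the classifying space of the diffeomorphism group of a closed smooth manifold. In particular, every simply connected graded commutative $\QQ$-algebra of finite type is, in that range, the ring of all characteristic classes of smooth bundles with a fixed fiber.

The same manifold solves the corresponding problems for block diffeomorphisms and for homotopy automorphisms. For homotopy automorphisms we also give simply connected examples. The proof combines a rigidified Sullivan model for the path fibration with relative hyperbolization, surgery and concordance theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper asks which rational homotopy types occur as classifying spaces of automorphism groups of a closed smooth manifold $M$. Smooth bundles, block bundles and fibrations with fiber $M$ are classified by the three spaces
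\begin{equation}\label{eq:three}
B\Diff(M)\longrightarrow B\tDiff(M)\longrightarrow B\aut(M).
\end{equation}

The known calculations in high dimensions give very special answers. Berglund and Madsen \cite{BM} constructed dg Lie algebra models for block diffeomorphisms and homotopy automorphisms of simply connected manifolds relative to a disk. For $\#^gS^d\times S^d$ their models have zero differential, and the stable cohomology is a free graded commutative algebra. The stable cohomology of the diffeomorphism group is free as well \cite{MW,GRW}. One may wonder whether any structure of this kind is forced by the fact that the space classifies manifold bundles. We show that none is.

Write $B_\QQ[k]$ for the $k$th Postnikov section of the rationalization of $B$. Recall that a group is \emph{locally finite} if its finitely generated subgroups are finite. Such groups are rationally acyclic.

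\begin{theorem}\label{thm:main}
Let $B$ be a simply connected space of finite $\QQ$-type and let $k\geq2$. There is a closed connected orientable smooth manifold $M$ and a map $B\aut(M)\to B_\QQ[k]$ with the following property. If $\mathcal B$ is any of the three spaces in \eqref{eq:three}, then $\pi_1(\mathcal B)$ is locally finite, and the map $\mathcal B\to B_\QQ[k]$ induces isomorphisms
\begin{align*}
\pi_j(\mathcal B)\tensor\QQ&\cong\pi_j(B)\tensor\QQ,&&2\leq j\leq k,\\
\HH^j(\mathcal B;\QQ)&\cong\HH^j(B;\QQ),&&0\leq j\leq k.
\end{align*}
\end{theorem}

Here $\Diff(M)$ is the full diffeomorphism group, with no marking or tangential structure. Since the isomorphisms come from a map, they respect products and all higher operations. Taking $B$ formal, or coformal, gives the following.

\begin{corollary}
Fix $k$.
\begin{enumerate}
\item Every graded commutative $\QQ$-algebra $H$ of finite type with $H^0=\QQ$ and $H^1=0$ is isomorphic in degrees $\leq k$ to $\HH^*(B\Diff(M);\QQ)$ for some closed manifold $M$.
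\item Every positively graded Lie algebra of finite type over $\QQ$ is isomorphic in degrees $\leq k$ to the Samelson Lie algebra $\pi_{>0}(\Diff(M))\tensor\QQ$ for some closed manifold $M$.
\end{enumerate}
\end{corollary}

The manifolds of Theorem \ref{thm:main} have infinite fundamental groups. For homotopy automorphisms this can be avoided.

\begin{theorem}\label{thm:simply connected}
For $B$ and $k$ as above, there is a simply connected closed smooth manifold $M$ with $\pi_0\aut(M)$ finite, and a map $B\aut(M)\to B_\QQ[k]$ that induces isomorphisms on rational homotopy and cohomology in degrees $\leq k$.
\end{theorem}

The closest earlier question is Schlessinger's, who asked which simply connected rational homotopy types are universal covers of spaces $B\aut(X)$, for $X$ an arbitrary simply connected space; see \cite[p.~519]{FHT} and \cite[\S9.4]{SS}. Realization and non-realization results for $X$ with finite dimensional rational homotopy are due to Lupton and Smith \cite{LS} and, recently, Bai, Liu and Zha \cite{BLZ}. For finite groups, realization theorems were proved by Costoya and Viruel \cite{CV} for self-equivalences of rational spaces, and by Belolipetsky and Lubotzky \cite{BeL} for isometries of hyperbolic manifolds. The case $B=*$ of Theorem \ref{thm:main} is in essence the calculation of Farrell and Hsiang \cite{FH} for aspherical manifolds, which we use. In spirit, our results are analogs of Vakil's ``Murphy's law'' for moduli spaces of varieties \cite{Va}.

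\begin{remark}
The restriction to a range cannot be removed for all $B$, since there are uncountably many rational homotopy types of finite type and only countably many closed manifolds. We do not determine which types occur in all degrees, and we make no claim about Schlessinger's question in its original form. The dimension of $M$ is very large compared with $k$.
\end{remark}

There are three difficulties. The first is to make $\Omega B$ act on a finite complex without creating other automorphisms. In \S\ref{sec:algebra} we apply a Rees construction in several variables to the Sullivan model of the path fibration of $B$. One group of filtrations freezes the base, and the automorphisms that remain are the translations of the fiber.

The second is that surgery theory adds homotopy to $B\tDiff(M)$ for every rational homology class of $M$ that its fundamental group does not account for. In \S\ref{sec:complex} we modify the complex so that a finite group $G$ acts with no invariants in reduced homology, while the $G$-invariant automorphisms are still the prescribed ones. In \S\ref{sec:manifold} we use $G$ as a monodromy group and attach the resulting family to a closed aspherical manifold $K$ by surgery. This gives a rational homology equivalence $M\to K$. The idea that such a condition makes a non-aspherical manifold rigid in the sense of surgery appears in work of Kreck and L\"uck \cite{KL}.

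The third is to show that Poincar\'e duality and the infinite fundamental group contribute nothing further. This is done in \S\ref{sec:aut}. We pass to diffeomorphisms in \S\ref{sec:diff}.

Throughout, we replace $B$ by $B_\QQ[k]$. Derivations are graded homologically, and (co)homology is rational unless other coefficients are shown.

\section{A rigid model for the path fibration}\label{sec:algebra}
In this section we construct a Sullivan algebra $S$ with an auxiliary grading, whose homogeneous derivations compute the homotopy groups of $B$.

\subsection{Models without diagonal symmetries}

\begin{lemma}\label{lemma:diagonal}
There is a Sullivan model $R=(\Lambda(t_1,\ldots,t_\nu),d)$ for $B$, with $|t_i|\geq2$ and $dt_i\in\Lambda(t_1,\ldots,t_{i-1})$, whose only automorphism of the form $t_i\mapsto\lambda_it_i$ is the identity.
\end{lemma}

\begin{proof}
Start with the minimal model. Adjoin generators $a,b,a',b'$ of degrees $2,3,3,4$ with $da=b$ and $da'=b'$. Given distinct monomials $x,x'$ of the same degree $\geq3$, we may \emph{tie} them by adjoining generators $v,u$ with
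$$dv=-d(x+x'),\qquad du=v+x+x'.$$
This does not change the quasi-isomorphism type, and it forces a diagonal automorphism to multiply $u,v,x,x'$ by the same scalar. Tie $b$ to $a'$ and $b'$ to $a^2$. The scalar $\lambda$ of $a$ then satisfies $\lambda=\lambda^2$, so $a,b,a',b'$ are fixed. Finally, for each generator $t$ of the minimal model, tie $at$ to the monomial $a^j$ or $a^jb$ of the same degree.
\end{proof}

\subsection{The path algebra}
Choose integers $2\leq w_1<\cdots<w_\nu$ so that, when $t_i$ is given \emph{level} $w_i$, every monomial in $dt_i$ has level less than $w_i$. Let $R'$ be a second copy of $R$, with generators $t_i'$ of level $0$, and put
$$\mathcal C=R'\tensor R\tensor\Lambda(y_1,\ldots,y_\nu),$$
where $y_i$ has degree $|t_i|-1$ and level $w_i$. Write $w(x)$ for the level of a monomial $x$, and $F_p$ for the span of the monomials of level $\leq p$. Define an $R'$-algebra map $\mu\colon\mathcal C\to R'$ by $\mu(t_i)=t_i'$ and $\mu(y_i)=0$.

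We extend the differential to $\mathcal C$ by formulas
$$dy_i=t_i-t_i'-\xi_i,\qquad \xi_i\in F_{w_i-1}\mathcal C\cap\ker\mu.$$
Suppose this has been done for indices less than $i$. Then the differential is defined on $F_{w_i-1}\mathcal C$. Its associated graded differential sends $y_j$ to $t_j$ and $t_j$ to zero, so the graded pieces of positive level are acyclic. Hence $F_{w_i-1}\mathcal C\cap\ker\mu$ is acyclic, and it contains an element $\xi_i$ with $d\xi_i=dt_i-dt_i'$. This completes the induction.

Let $C=\QQ\tensor_{R'}\mathcal C$. The same argument shows that $\mu$ and all the augmentations $F_pC\to\QQ$, $p\geq0$, are quasi-isomorphisms. Let $\gl$ be the dg Lie algebra of $R$-linear derivations $\theta$ of $C$ such that $\theta(y_i)\in F_{w_i}C$ for all $i$.

An element of $\pi_{j+1}(B)$ is represented by a morphism $\alpha\colon R'\to\HH^*(S^{j+1})=\QQ\oplus\QQ z$. The base change of $\mathcal C$ along $\alpha$ has differential $d+z\theta_\alpha$ for a cycle $\theta_\alpha\in\gl_j$.

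\begin{lemma}\label{lemma:KS}
We have $\HH_0(\gl)=0$, and $\alpha\mapsto[\theta_\alpha]$ is an isomorphism $\pi_{j+1}(B)\to\HH_j(\gl)$ for $j\geq1$.
\end{lemma}

\begin{proof}
Let $T'$ and $Y$ be the spans of the $t_i'$ and of the $y_i$, with the differentials induced on indecomposables. Composition with the augmentation defines a chain map $\gl\to\Hom(Y,\QQ)$. Filtering by the first index $i$ with $\theta(y_i)\ne0$ reduces it to the maps $F_{w_i}C\to\QQ$, so it is a quasi-isomorphism. Since $Y$ lies in positive degrees, $\HH_0(\gl)=0$.

The inclusion $R\to\mathcal C$ is a quasi-isomorphism of Sullivan algebras, so it induces one on indecomposables \cite[Proposition 14.13]{FHT}. Thus the quotient complex $T'\oplus Y$ is acyclic, and the component $Y\to T'$ of its differential is a quasi-isomorphism of degree one. Its dual sends $\alpha|_{T'}$ to the image of $\theta_\alpha$ in $\Hom(Y,\QQ)$. The homology of $\Hom(T',\QQ)$ is $\pi_*(B)$, and the claim follows.
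\end{proof}

\subsection{Homogenization}
Put $r=\nu+2$ and $c=w_\nu$. To each monomial $x$ of $C$ assign a vector $\ell(x)\in\ZZ^r$, additively in $x$, by
\begin{align*}
\ell_a(t_i)&=\delta_{ai}-c|t_i|,&\ell_a(y_i)&=0\qquad(1\leq a\leq\nu),\\
\ell_{\nu+1}(t_i)&=0,&\ell_{\nu+1}(y_i)&=w_i,\\
\ell_{\nu+2}(t_i)&=w_i,&\ell_{\nu+2}(y_i)&=w_i.
\end{align*}
Order $\ZZ^r$ coordinatewise and let $e_1,\ldots,e_r$ be its standard basis.

\begin{lemma}\label{lemma:weights}
Let $x$ be a monomial of $C$.
\begin{enumerate}
\item $\ell(x)\leq\ell(y_i)$ if and only if $w(x)\leq w_i$.
\item If $x$ occurs in $dt_i$, then $\ell(x)\leq\ell(t_i)$.
\item If $\ell(x)\leq\ell(t_i)$ and $|x|\leq|t_i|$, then $x=t_i$.
\item If $\ell(x)\leq v$ and $v_r\leq1$, then $x=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $\ell_a(x)\leq0$ for $a\leq\nu$, and that $\ell_{\nu+1}(x)\leq w(x)$. Next, let $x_a$ be the exponent of $t_a$ in $x$. The inequality $\ell(x)\leq\ell(t_i)$ says that $x$ contains no $y_j$, that $w(x)\leq w_i$, and that
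$$x_a-\delta_{ai}\leq c(|x|-|t_i|)\quad\text{for all }a\leq\nu.$$
If $x$ occurs in $dt_i$, the right side is $c\geq w(x)\geq x_a$, which proves (2). If $|x|<|t_i|$ the inequalities fail, since $c\geq2$. If $|x|=|t_i|$ they say that $x$ divides $t_i$. This proves (3). Finally, (4) holds because all generators have level at least $2$.
\end{proof}

Introduce variables $s_1,\ldots,s_r$ of degree zero, and define
$$\mathcal S=\bigoplus_{v\in\ZZ^r}\ \bigoplus_{\ell(x)\leq v}R'\cdot xs^v\ \subset\ \mathcal C[s_1^{\pm1},\ldots,s_r^{\pm1}],\qquad S=\QQ\tensor_{R'}\mathcal S.$$
We call $v$ the \emph{weight} of $xs^v$. By (1) and (2) these are dg algebras, and their differentials preserve weight. The algebra $S$ is free on the generators
$$s_a,\qquad t_is^{\ell(t_i)},\qquad y_is^{\ell(y_i)}.$$
Its differential is decomposable, because these generators have distinct weights.

Define the \emph{height} of a weight by $h(v)=v_1+\cdots+v_{r-1}+c'v_r$, where the integer $c'$ is so large that all generators have positive height. Write $S_{(p)}$ for the part of height $p$. It is finite dimensional, and $S_{(0)}=\QQ$. A homomorphism $\lambda\colon\ZZ^r\to\QQ^\times$ acts on $S$ by multiplication by $\lambda(v)$ in weight $v$. We call these automorphisms \emph{scalings}.

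\begin{proposition}\label{prop:S}
Let $\Der^0S$ be the complex of weight preserving derivations of $S$.
\begin{enumerate}
\item The inclusion $\gl\to\Der^0S$ is an isomorphism on $\HH_j$ for $j\geq1$.
\item Every weight preserving automorphism of $S$ is homotopic to a scaling, by a weight preserving homotopy.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:weights}, a weight preserving derivation of positive degree vanishes on $s_a$ and $t_is^{\ell(t_i)}$, and sends $y_is^{\ell(y_i)}$ into $F_{w_i}C\cdot s^{\ell(y_i)}$. So the subcomplex $\gl$ is everything in positive degrees, which proves (1).

A weight preserving automorphism $\varphi$ multiplies each $s_a$ by a scalar. After composing with a scaling, it fixes the $s_a$ and so comes from an automorphism of $C$. This is diagonal on the $t_i$ by Lemma \ref{lemma:weights}(3), hence the identity on $R$ by Lemma \ref{lemma:diagonal}. Furthermore, $\varphi(y_i)$ is a multiple of $y_i$ plus a polynomial in generators of smaller index. Comparing the coefficients of $t_i$ in $d\varphi(y_i)=\varphi(dy_i)$ shows that the multiple is $1$. Thus $\varphi$ is unipotent, and $\log\varphi$ is a cycle in $\gl_0$. It is a boundary by Lemma \ref{lemma:KS}, so $\varphi$ is homotopic to the identity, cf.~\cite[\S6]{Su}.
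\end{proof}

\section{Automorphisms of highly connected complexes}\label{sec:complex}
We now pass from $S$ to finite dimensional algebras, and from these to spaces.

\subsection{Multilinear algebras}
Fix an integer $l\geq2$ that bounds the heights of the generators of $S$. Define
$$A_0=S\Big/\bigoplus_{p>l}S_{(p)},\qquad
A=\bigoplus_{I\subseteq\{1,\ldots,l\}}S_{(|I|)}\,\epsilon_I\ \subset\ S\tensor\QQ[\epsilon_1,\ldots,\epsilon_l]/(\epsilon_1^2,\ldots,\epsilon_l^2),$$
where $\epsilon_I=\prod_{i\in I}\epsilon_i$, and the $\epsilon_i$ are cycles of degree and weight zero. The group
$$G=(\ZZ/2)^l\rtimes\Sigma_l$$
acts on $A$ by signed permutations of the $\epsilon_i$. It has no invariants in the augmentation ideal $\overline A$.

\begin{lemma}\label{lemma:multilinear}
For $p\geq1$, tensoring with the product of the $\epsilon_I$ is a bijection from the weight preserving linear maps $\overline A_0^{\tensor p}\to\overline A_0$ to the $G$-equivariant weight preserving linear maps $\overline A^{\tensor p}\to\overline A$. These bijections respect differentials, composition and permutation of the inputs.
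\end{lemma}

\begin{proof}
Consider a non-zero component of an equivariant map, with inputs indexed by $I_1,\ldots,I_p$ and output indexed by $I$. Equivariance for $(\ZZ/2)^l$ implies that each element of $I$ lies in an odd number of the $I_j$. Preservation of height gives $|I|=\sum|I_j|$. So $I$ is the disjoint union of the $I_j$. The group $\Sigma_l$ is transitive on tuples of disjoint sets of given sizes, and stabilizers act trivially on the corresponding summands. This proves bijectivity, and the rest is clear.
\end{proof}

\subsection{The choice of degrees}
Given a homomorphism $\delta\colon\ZZ^r\to2\ZZ$, we regrade all our algebras by adding $\delta(v)$ to the degree in weight $v$. This affects neither signs nor the degrees of weight preserving maps.

A \emph{homology degree of weight $v$} is an integer $q\geq0$ such that $A$ is non-zero in degree $q$ and weight $v$. A \emph{homotopy degree of weight $v$} is a number
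$$b=1+(q_1-1)+\cdots+(q_p-1),\qquad p\geq1,$$
where the $q_i$ are homology degrees of non-zero weights adding up to $v$. The algebra $A_0$ gives the same numbers.

\begin{lemma}\label{lemma:gaps}
There is a constant $\kappa$ such that, for every $\rho>\kappa$, one can choose $\delta$ and an even integer $n$ with the following properties. For every homotopy degree $b$ of weight $v$ and every homology degree $q$ of weight $v'$,
\begin{enumerate}
\item $b>\rho$ and $n\geq2q+4\rho$,
\item $|b-q|\leq\kappa$ if $v=v'$, and $|b-q|>\rho$ if $v\neq v'$,
\item $|b+q-n|>\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $A$ lies in degrees between $0$ and $\kappa_0$ before regrading. Then $|q-\delta(v')|\leq\kappa_0$ and $|b-\delta(v)|\leq(\kappa_0+1)h(v)$. Put $\kappa=(\kappa_0+1)(l+1)$. This settles the case $v=v'$.

Choose a homomorphism $g\colon\ZZ^r\to\ZZ$ that is injective on the finitely many weights of $S$ of height $\leq l$, and put
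$$\delta=2Dh+2D'g,\qquad n=(6l+1)D.$$
First take $D'>\rho+\kappa$. This gives (2) when $v\ne v'$ have equal heights. Then let $D$ be a large even integer. If $h(v)\leq4l$, then $b$ and $q$ differ from $2Dh(v)$ and $2Dh(v')$ by amounts bounded independently of $D$, whereas $n$ is an odd multiple of $D$. If $h(v)>4l$, then $b>(8l+1)D$. In both cases the remaining inequalities hold for large $D$.
\end{proof}

The number $\rho>\kappa+k+2$ will be specified in \S\ref{sec:N}. We fix $\delta$ and $n$ accordingly.

\subsection{Equivariant automorphisms}
Let $X_\QQ$ be the pointed rational $G$-space modeled by $A$. Its Quillen model $\LL$ is the free Lie algebra on the desuspended dual of $\overline A$. Hence the homology of $X_\QQ$ lies in homology degrees, and the homotopy of any wedge of copies of $X_\QQ$ lies in homotopy degrees. In particular $X_\QQ$ is $\rho$-connected.

Applying the construction of $A$ to $\mathcal S$ instead of $S$ gives an augmented $R'$-algebra, free as a graded $R'$-module, with fiber $A$. It models a fibration with section and fiberwise $G$-action,
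\begin{equation}\label{eq:family}
X_\QQ\to\mathcal X\to B.
\end{equation}

\begin{proposition}\label{prop:X}
\begin{enumerate}
\item $\pi_j\aut(X_\QQ)=0$ for $\kappa<j<\rho$.
\item For $1\leq j\leq k$, the classifying map of \eqref{eq:family} induces an isomorphism
$$\pi_{j+1}(B)\cong\big(\pi_j\aut(X_\QQ)\big)^G.$$
\item The group $G$ embeds in $\pi_0\aut(X_\QQ)$, and every element of its normalizer is the product of an element of $G$ and a scaling. In particular, the normalizer acts trivially on the groups in (2).
\end{enumerate}
\end{proposition}

\begin{proof}
For $1\leq j<\rho$, free and based automorphisms have the same $\pi_j$, namely $\HH_j(\Der\LL)$; see \cite[Chapitre VII]{Ta} or \cite[\S3]{BM}. By Lemma \ref{lemma:gaps}(2), a derivation of degree $0\leq j\leq\rho$ preserves weight, and it vanishes if $j>\kappa$. This proves (1).

The complex $\Der\LL$ is the Harrison complex of $\overline A$, made up of multilinear maps $\overline A^{\tensor p}\to\overline A$. By Lemma \ref{lemma:multilinear}, its $G$-invariant part of weight zero is isomorphic to the weight zero Harrison complex of $\overline A_0$. The latter involves only heights $\leq l$, where $A_0$ coincides with the free algebra $S$. So the inclusion of the strict derivations $\Der^0S$ is a quasi-isomorphism. The pullback of \eqref{eq:family} along $\alpha\in\pi_{j+1}(B)$ has differential $d+z\theta_\alpha$, so it is classified by the Harrison cocycle $\theta_\alpha$, cf.~\cite{La}. Now (2) follows from Lemma \ref{lemma:KS} and Proposition \ref{prop:S}(1).

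For (3), Lemmas \ref{lemma:weights}(4) and \ref{lemma:gaps}(2) show that $\HH^{\delta(e_1)}(X_\QQ)$ has basis $s_1\epsilon_1,\ldots,s_1\epsilon_l$, and that the products $s_1^2\epsilon_i\epsilon_j$, $i<j$, are independent in cohomology. The group $G$ acts faithfully on this vector space. The classes of square zero in it are the multiples of basis vectors, so every self-equivalence $f$ acts by a monomial matrix. After multiplying $f$ by an element of $G$, the matrix is diagonal with positive entries. If $f$ normalizes $G$, the entries are equal, and therefore $f$ centralizes $G$.

Such an $f$ has a $G$-equivariant representative. Indeed, the automorphism group of a $G$-equivariant minimal Quillen model maps onto $\pi_0\aut(X_\QQ)$ with unipotent kernel, and a finite group has trivial first cohomology with coefficients in a unipotent group over $\QQ$. So $f$ is represented by an equivariant endomorphism of $\LL$, that is, by an equivariant $C_\infty$-morphism from $\overline A$ to itself. It preserves weight by Lemma \ref{lemma:gaps}(2). By Lemma \ref{lemma:multilinear} it is induced from a weight preserving $C_\infty$-quasi-isomorphism of $\overline A_0$.

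Since $S$ is free and agrees with $A_0$ in heights $\leq l$, this morphism is homotopic to one induced by an endomorphism of $S$. The endomorphism is a quasi-isomorphism in heights $\leq l$. As $S$ is generated in these heights and has decomposable differential, it is an automorphism. Proposition \ref{prop:S}(2) now shows that $f$ is a scaling. Scalings commute with weight preserving derivations, which gives the last assertion.
\end{proof}

\begin{remark}\label{rem:X0}
The same proof, with $G$ omitted, applies to the space $X_{0,\QQ}$ modeled by $A_0$. There is a map $B\to B\aut(X_{0,\QQ})$ that is an isomorphism on $\pi_j$ for $2\leq j\leq k+1$, and every self-equivalence of $X_{0,\QQ}$ is a scaling.
\end{remark}

\section{Construction of the manifolds}\label{sec:manifold}
We realize $G$ as a monodromy group over an aspherical complex $N$, embed $N$ in a closed aspherical manifold $K$, and perform surgery on $K$.

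\subsection{An aspherical complex}\label{sec:N}
Fix an odd integer $\sigma>\kappa+k+2$.

\begin{lemma}\label{lemma:N}
There is a finite aspherical complex $N$, with fundamental group $\pi$, and a surjection $\pi\to G$ such that
\begin{enumerate}
\item $\HH^*(N;U)\cong U^G\tensor\HH^*(S^\sigma\times S^\sigma)$ for every $\QQ G$-module $U$,
\item $\HH^p(N;U)=0$ for $p<\sigma$ if $U$ is a free $\QQ\pi$-module,
\item $\pi$ is a $\mathrm{CAT}(0)$ group and a product of two infinite groups.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite $\sigma$-skeleton of $BG$. Counting Euler characteristics in the representation ring shows that the top homology of its universal cover is $\QQ\oplus(\QQ G)^a$ for some $a$. Attach $a$ cells of dimension $\sigma+1$ to kill the free summand. The resulting complex $Y$ has $\HH^*(Y;U)=U^G\tensor\HH^*(S^\sigma)$. By Leary's version of the Kan--Thurston theorem \cite[Theorem A]{Le}, there is a finite locally $\mathrm{CAT}(0)$ complex $N_1$ with a map to $Y$ that is a homology isomorphism for all local coefficients on $Y$. In particular, $\pi_1(N_1)$ maps onto $G$.

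Let the group of vectors $c\in(\ZZ/2)^\sigma$ with $\sum c_i=0$ act on the torus $(\RR/\ZZ)^\sigma$ by
$$(c\cdot x)_i=(-1)^{c_i}x_i+c_{i+1}/2,$$
with indices taken modulo $\sigma$. As $\sigma$ is odd, every $c\ne0$ has an index with $c_i=0$ and $c_{i+1}=1$, so the action is free. The only invariant forms $dx_I$ are those with $I$ empty or everything. Thus the quotient $N_2$ is a flat rational homology sphere (a Hantzsche--Wendt manifold).

Put $N=N_1\times N_2$. Then (3) is clear, and (1) and (2) follow from the K\"unneth formula and Poincar\'e duality for $N_2$.
\end{proof}

The complex $N$ depends only on $G$, $\kappa$ and $k$. We now set
$$\rho=\dim N+\kappa+k+10.$$
Let $m$ be the sum of $\dim N$ and the largest homology degree. Then $n\geq2m+2\rho$.

For a fibration $Z$ with simply connected fiber, we write $Z_\QQ$ for its fiberwise rationalization. We use throughout that, over a finite complex, the components of the space of sections are nilpotent and are rationalized by $Z\to Z_\QQ$ \cite{Mo}.

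\begin{lemma}\label{lemma:E}
There is a fibration $X\to E\to N$ with a section such that $X$ is a finite complex and $E_\QQ$ is the fibration associated to the action of $\pi$ on $X_\QQ$ through $G$. The pair $(E,N)$ is equivalent to a finite relative complex with cells of dimension greater than $\rho$ and at most $m$, and $\HH_*(E,N)=0$.
\end{lemma}

\begin{proof}
Each $\rHH_q(X_\QQ)$ has a basis that $G$ permutes up to sign. It is therefore the reduced homology of a wedge $W_q$ of $(q-1)$-spheres on which $G$ acts by permutations and reflections, and $W_q$ is equivariantly a double suspension. An equivariant minimal Quillen model presents $X_\QQ$ as an iterated mapping cone on the $(W_q)_\QQ$.

Suppose that the part $E^{<q}$ has been constructed. The fiberwise based homotopy classes of maps from the $W_q$-bundle over $N$ to $E^{<q}$ form an abelian group, whose rationalization is the corresponding group for $E^{<q}_\QQ$. Choose a map that represents a non-zero multiple of the required attaching map, and take its fiberwise cone. This has the right rationalization, and completes the induction. The vanishing of $\HH_*(E,N)$ follows from $\rHH_*(X)^G=0$ and Lemma \ref{lemma:N}(1).
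\end{proof}

\subsection{An aspherical manifold}

\begin{proposition}\label{prop:K}
There is a closed oriented aspherical smooth $n$-manifold $K$ containing $N$, with fundamental group $\Pi$, such that
\begin{enumerate}
\item $\pi$ embeds in $\Pi$, and every finite subset of $\Pi/\pi$ with at least two elements has trivial stabilizer,
\item $\Pi$ has trivial center and $\Out(\Pi)$ is finite,
\item $\Pi$ satisfies the Farrell--Jones conjectures in $K$- and $L$-theory.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be a smooth regular neighborhood of $N$ in $S^n$, so that $\pi_1(\partial U)=\pi$. Apply relative strict hyperbolization \cite{CD,DJW} to the complement of its interior. By \cite[Theorem 1.1 and \S4]{Be}, the result is a compact oriented smooth manifold $K_0$ with incompressible boundary $\partial U$, and $\pi_1(K_0)$ is non-elementary and hyperbolic relative to $\pi$. Moreover, coning off the boundary components of the universal cover of $K_0$ gives a $\mathrm{CAT}(-1)$ space. Put $K=K_0\cup U$. Its universal cover is obtained by attaching contractible copies of $\widetilde U$ in place of the cones. So $K$ is aspherical, with $\Pi=\pi_1(K_0)$.

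Peripheral subgroups of torsion-free relatively hyperbolic groups are malnormal \cite{Os}. So the stabilizer in (1) is finite, hence trivial. Malnormality also shows that the center is trivial.

The group $\pi$ is a product of infinite groups, so it is not hyperbolic relative to proper subgroups. If $\Out(\Pi)$ were infinite, then \cite[Theorem 1.12]{DS} would give a splitting of $\Pi$ over a virtually cyclic or parabolic subgroup. Such a subgroup has cohomological dimension at most $n-2$. The vertex groups would have infinite index, and the Mayer--Vietoris sequence would give $\HH_n(\Pi)=0$, which is false.

Finally, $\mathrm{CAT}(0)$ groups satisfy the Farrell--Jones conjectures \cite{BL,We}. By \cite{Ba}, the conjectures for a relatively hyperbolic group reduce to its parabolic subgroups and their overgroups of index two. By malnormality, such overgroups are parabolic here.
\end{proof}

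\subsection{The manifold $M$}
The complex $K\cup_NE$ retracts onto $K$, and it is obtained from $K$ by attaching cells of dimension less than $n/2$. Pull back the stable normal bundle of $K$ along the retraction. Surgery below the middle dimension \cite[\S1]{Wa} realizes the cells as handles. We get an oriented cobordism $V$ from $K$ to a closed manifold $M$, with
$$V\simeq K\cup_NE\quad\text{relative to }K,$$
whose handles have index greater than $\rho$ and at most $m$. This $M$ is the manifold of Theorem \ref{thm:main}.

The inclusion $M\to V$ is $(n-m)$-connected, so $\pi_1(M)=\Pi$. By Lemma \ref{lemma:E} and duality,
\begin{equation}\label{eq:acyclic}
\HH_*(V,K)=0=\HH_*(V,M).
\end{equation}
Hence $M\to V\to K$ is a rational homology equivalence of degree one. The universal cover of $V$ is
$$\widetilde V\simeq\widetilde V/\widetilde K\simeq\bigvee_{\Pi/\pi}X,$$
where $\Pi$ permutes the summands and $\pi$ acts on the summand of the trivial coset by monodromy. We identify $X$ with this summand.

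\section{Homotopy automorphisms}\label{sec:aut}
We write $\map_K$ for the derived space of maps over $K$. Since $\Pi$ has trivial center, the component of $\map(M,K)$ containing a $\pi_1$-isomorphism is contractible. Consequently
$$\pi_j\aut(M)\tensor\QQ\cong\pi_j\map_K(M,M_\QQ),\qquad j\geq1,$$
and the kernel of $\pi_0\aut(M)\to\Out(\Pi)$ is the group of homotopy classes of self-equivalences over $K$.

\subsection{Higher homotopy groups}

\begin{lemma}\label{lemma:vanishing}
If $b\geq2$ and $|b-a|\leq k+2$, then the groups
$$\HH^a(V,M;\pi_b(V)\tensor\QQ),\quad\HH^a(V,E;\pi_b(V)\tensor\QQ),\quad\HH^a(E;\pi_b(\widetilde V,X)\tensor\QQ)$$
are zero.
\end{lemma}

\begin{proof}
We may assume that $b$ is a homotopy degree. Put $U=\pi_b(V)\tensor\QQ$ and $U'=\pi_b(\widetilde V,X)\tensor\QQ$. The retractions onto finite subwedges decompose $U$ as a direct sum indexed by the non-empty finite subsets of $\Pi/\pi$. By Proposition \ref{prop:K}(1), $U$ is the sum of a free $\QQ\Pi$-module and a module induced from $\pi$, while $U'$ is a free $\QQ\pi$-module.

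By duality, the first group is $\HH_{n+1-a}(E,N;U)$. It can be non-zero only if $n+1-a=p+q$, where $0\leq p\leq\dim N$ and $q$ is a homology degree. Then $b-a=(b+q-n)+p-1$, which contradicts Lemma \ref{lemma:gaps}(3).

The second group is $\HH^a(K,N;U)$. We have $\HH^{a-1}(N;U)=0$ because $b>\rho$. By Shapiro's lemma, $\HH^a(K;U)\cong\HH_{n-a}(\Pi;U)$ vanishes unless $0\leq n-a\leq\dim N$. This is excluded by Lemma \ref{lemma:gaps}(3) with $q=0$.

The third group is built from the groups $\HH^p(N;\HH^q(X)\tensor U')$ with $p+q=a$. Their coefficients are free, so they vanish unless $\sigma\leq p\leq\dim N$. Now $b-a=(b-q)-p$. By Lemma \ref{lemma:gaps}(2), either $b-a\leq\kappa-\sigma$ or $|b-a|>\rho-\dim N$. Both are impossible.
\end{proof}

We also need a standard consequence of the Freudenthal theorem and parametrized Poincar\'e duality, see \cite{KW} and \cite[Chapter 19]{MS}. Let $Y\to M$ be a fibration with a section over a closed oriented $n$-manifold, with $c$-connected fiber. Evaluation on the fundamental class gives a bijection
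$$\pi_j\Gamma(Y_\QQ)\cong\HH_{n+j}(Y,M),\qquad n\leq n+j\leq2c,$$
where $\Gamma$ denotes the space of sections. Apply this to the homotopy pullback $Y=M\times_VM$ with its diagonal section, and $c=n-m-1$. Using the first projection $Y\to M$, we have $\HH_i(Y,M)\cong\HH_{i+1}(M,Y)$. The map from this group to $\HH_{i+1}(V,M)$ is an isomorphism for $i<2c$, by the Serre spectral sequence. Thus the homotopy fiber $\Phi$ of $\map_K(M,M_\QQ)\to\map_K(M,V_\QQ)$ satisfies
\begin{equation}\label{eq:fiber}
\pi_j(\Phi)\cong\HH_{n+j+1}(V,M),\qquad0\leq j\leq k.
\end{equation}

\begin{proposition}\label{prop:higher}
For $1\leq j\leq k$, restriction to $X$ in the universal cover induces an isomorphism
$$\pi_j\aut(M)\tensor\QQ\cong\big(\pi_j\aut(X_\QQ)\big)^G.$$
A map $M\to M$ over $K$ whose restriction $X\to\widetilde V$ is homotopic to the inclusion lies in the base component of $\map_K(M,M_\QQ)$.
\end{proposition}

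\begin{proof}
Consider the maps
\begin{multline*}
\map_K(M,M_\QQ)\to\map_K(M,V_\QQ)\leftarrow\map_K(V,V_\QQ)\\
\to\map_K(E,V_\QQ)\leftarrow\map_N(E,E_\QQ)\to\map(X,X_\QQ).
\end{multline*}
The first has $k$-connected fiber over the base point, by \eqref{eq:acyclic} and \eqref{eq:fiber}. The next three are bijective on $\pi_j$ for $0\leq j\leq k$, since their obstruction groups are the three groups of Lemma \ref{lemma:vanishing}.

The last map restricts a space of sections over $N$ to a fiber. Apart from the invariants, its spectral sequence involves in this range only the groups $\HH^p(N;\pi_a\aut(X_\QQ))$ with $p\geq1$, $a\geq1$ and $-1\leq a-p\leq k$. Here $a<\rho$. If $a>\kappa$, the coefficients vanish by Proposition \ref{prop:X}(1). Otherwise $p\leq\kappa+1<\sigma$, and the group vanishes by Lemma \ref{lemma:N}(1). So the last map is an isomorphism onto the $G$-invariants for $1\leq j\leq k$, and only the base component is sent to the base component. Since $X$ is a retract of $\widetilde V$, both statements follow.
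\end{proof}

\begin{corollary}\label{cor:cover}
The $k$th Postnikov section of the universal cover of $B\aut(M)$ is rationally equivalent to $B$.
\end{corollary}

\begin{proof}
Let $P$ be the $(n-m-1)$st Postnikov section of $V_\QQ$, which is also that of $M_\QQ$. By functoriality there is a map $B\aut(M)\to B\aut(P)$. For $1\leq j\leq k$ we have
$$\pi_j\aut(P)\cong\pi_j\map_K(V,P)\cong\pi_j\map_K(E,P)\cong\pi_j\map_K(E,V_\QQ),$$
by Lemma \ref{lemma:vanishing} and because $n-2m>k+2$. So this map is a rational isomorphism on $\pi_2,\ldots,\pi_{k+1}$.

The space $P$ was constructed functorially from the pointed $G$-space $X_\QQ$. Applying the construction to the fibers of \eqref{eq:family} gives a map $B\to B\aut(P)$. By Propositions \ref{prop:X}(2) and \ref{prop:higher}, it too is an isomorphism on $\pi_2,\ldots,\pi_{k+1}$.
\end{proof}

\subsection{The mapping class group}

\begin{lemma}\label{lemma:restrict}
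Every $f\in\aut(M)$ has a lift $\widetilde f$ whose restriction $X\to\widetilde V$ is homotopic to a self-equivalence $f_X$ of the summand $X$. The class of $f_X$ normalizes the monodromy group in $\pi_0\aut(X)$. This normalizer is finite, and $f$ acts trivially on $\pi_j\aut(M)\tensor\QQ$ for $1\leq j\leq k$.
\end{lemma}

\begin{proof}
Choose a lift, equivariant with respect to an automorphism $\alpha$ of $\Pi$. Its restriction to $X$ factors up to homotopy through a finite subwedge of $\bigvee X$. If it factors through two subwedges, then composing their retractions shows that it factors through their intersection. So there is a smallest one. Its indexing set is non-empty and invariant under $\alpha(\pi)$, hence a single point by Proposition \ref{prop:K}(1). After changing the lift, this point is the trivial coset.

The same argument applies to the inverse of $\widetilde f$. It follows that $\alpha(\pi)=\pi$, and that $f_X$ is an equivalence which normalizes the monodromy. By Proposition \ref{prop:X}(3), an element of the normalizer is rationally of the form $g\lambda$, with $g\in G$ and $\lambda$ a scaling. It acts invertibly on the integral lattice in $\HH^{\delta(e_a)}(X)\neq0$, so $\lambda(e_a)=\pm1$ for all $a$. The kernel of $\pi_0\aut(X)\to\pi_0\aut(X_\QQ)$ is finite \cite[\S10]{Su}, so the normalizer is finite.

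Under the isomorphism of Proposition \ref{prop:higher}, conjugation by $f$ becomes conjugation by $f_X$, which is trivial by Proposition \ref{prop:X}(3).
\end{proof}

\begin{proposition}\label{prop:mcg}
The group $\pi_0\aut(M)$ is locally finite.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the subgroup of self-equivalences over $K$ with $f_X\simeq id$. It has finite index by Proposition \ref{prop:K}(2) and Lemma \ref{lemma:restrict}. We show that it has a finite series with abelian torsion quotients.

The group $\mathcal K$ acts trivially on $\HH_q(\widetilde M;\ZZ)$ for $q<n-m$, since there this is generated as a $\Pi$-module by $\HH_q(X;\ZZ)$. By the spectral sequence of $M\to K$, it acts nilpotently on $\HH^a(M;\ZZ\Pi)$ for $a\leq m$. Its elements have degree one, so by duality it acts nilpotently on $\HH_q(\widetilde M;\ZZ)$ for all $q$. Hence it acts nilpotently on each $\pi_b(M)$, $b\geq2$, cf.~\cite{DZ}.

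Refine the Postnikov tower of $M$ through degree $n$ to a finite $\mathcal K$-invariant tower of spaces $p_i\colon M\to P_i$, with $P_0=K$. We arrange that the fiber of $P_{i+1}\to P_i$ has a single homotopy group $U_i$, in degree $b_i$, on which $\mathcal K$ acts trivially. Let $\mathcal K_i$ consist of the $f$ with $p_if\simeq p_i$ over $K$. The first of these groups is $\mathcal K$ and the last is trivial. For $f\in\mathcal K_i$, the difference between $p_{i+1}f$ and $p_{i+1}$ is an element
$$o(f)\in\operatorname{coker}\big(\pi_1(\map_K(M,P_i),p_i)\to\HH^{b_i}(M;U_i)\big),$$
which vanishes precisely when $f\in\mathcal K_{i+1}$. Since $f$ induces an automorphism of $P_{i+1}$ over $P_i$ that is the identity on $U_i$, the class $o(f)$ comes from $\HH^{b_i}(P_i;U_i)$. It is therefore fixed by $\mathcal K_i$, and $o$ is a homomorphism.

The rationalized cokernel is the corresponding group for $M_\QQ$. There $o(f)$ vanishes, by the second part of Proposition \ref{prop:higher}. So $\mathcal K_i/\mathcal K_{i+1}$ is an abelian torsion group.
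\end{proof}

The next lemma converts these results into a map to $B$.

\begin{lemma}\label{lemma:homology}
Let $\mathcal B$ be a connected space whose fundamental group is locally finite and acts trivially on $\pi_j(\mathcal B)\tensor\QQ$ for $2\leq j\leq k$. Then $\widetilde{\mathcal B}[k]\to\mathcal B[k]$ is a rational homology equivalence. Any rational equivalence $\widetilde{\mathcal B}[k]\to B$ extends over $\mathcal B[k]$, and every such extension gives an isomorphism $\HH^j(B)\cong\HH^j(\mathcal B)$ for $j\leq k$.
\end{lemma}

\begin{proof}
By induction over the Postnikov tower, the fundamental group acts unipotently on each $\HH_q(\widetilde{\mathcal B}[k])$. It is a torsion group, so it acts trivially. It is also rationally acyclic, which gives the first claim. The extension exists because $B$ is simply connected and rational. The last claim holds because $\mathcal B\to\mathcal B[k]$ is $(k+1)$-connected.
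\end{proof}

Corollary \ref{cor:cover}, Lemma \ref{lemma:restrict}, Proposition \ref{prop:mcg} and Lemma \ref{lemma:homology} together prove Theorem \ref{thm:main} for $B\aut(M)$.

\subsection{Simply connected manifolds}

\begin{proof}[Proof of Theorem \ref{thm:simply connected}]
Let $X_0$ be a simply connected finite complex of dimension $\leq m$ with model $A_0$. Let $V_0$ be a regular neighborhood of $X_0$ in $\RR^{n+1}$, and put $M_0=\partial V_0$. By duality and Lemma \ref{lemma:gaps}(3), the groups $\HH^a(V_0,M_0;\pi_b(V_0)\tensor\QQ)$ vanish for $|b-a|\leq k+2$. So
$$\pi_j\map(M_0,V_{0,\QQ})\cong\pi_j\map(X_0,X_{0,\QQ}),\qquad0\leq j\leq k.$$
As in \eqref{eq:fiber}, the fiber of $\map(M_0,M_{0,\QQ})\to\map(M_0,V_{0,\QQ})$ has homotopy groups $\HH_{n+j+1}(V_0,M_0)$. These vanish for $j\geq1$. For $j=0$, the resulting bijection with $\HH_n(M_0)$ sends $f$ to $f_*[M_0]-[M_0]$. So the components of the fiber are distinguished by the degree.

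It follows that $\pi_j\aut(M_0)\tensor\QQ\cong\pi_j\aut(X_{0,\QQ})$ for $1\leq j\leq k$. It also follows that a self-equivalence of $M_0$ is determined rationally by its degree and by the induced automorphism of $X_{0,\QQ}$. The latter is a scaling by Remark \ref{rem:X0}, and $\lambda(e_a)=\pm1$ by integrality. Hence $\pi_0\aut(M_0)$ is finite and acts trivially on these homotopy groups. Compare with $B$ through the automorphisms of a common Postnikov section, as in Corollary \ref{cor:cover}, and apply Lemma \ref{lemma:homology}.
\end{proof}

\section{Block diffeomorphisms and diffeomorphisms}\label{sec:diff}
It remains to study the fibers of the two maps in \eqref{eq:three}.

\subsection{The surgery sequence}

\begin{proposition}\label{prop:surgery}
The groups $\pi_j(\aut(M)/\tDiff(M))$ are locally finite for all $j\geq1$. The same holds for $K$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:K}(3), the Whitehead group of $\Pi$ vanishes. So the group in question is the smooth structure group $\mathcal S_\partial(M\times D^j)$. It lies in the surgery exact sequence \cite{Wa}
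$$\mathcal N_\partial(M\times D^{j+1})\to L_{n+j+1}(\ZZ\Pi)\to\mathcal S_\partial(M\times D^j)\to\mathcal N_\partial(M\times D^j)\to L_{n+j}(\ZZ\Pi).$$
Rationally, the last map is identified with the composite
$$\bigoplus_{i\geq1}\HH_{n+j-4i}(M)\to\bigoplus_{i\in\ZZ}\HH_{n+j-4i}(K)\to L_{n+j}(\ZZ\Pi)\tensor\QQ$$
of the map induced by $M\to K$ and the assembly map \cite{Ra}. For $j\geq1$ the terms with $i\leq0$ vanish, so the first map is an isomorphism by \eqref{eq:acyclic}. The second is an isomorphism by the Farrell--Jones conjecture. Therefore the structure group is an extension of abelian torsion groups. The same argument applies to $K$.
\end{proof}

\subsection{Concordances}

\begin{proposition}\label{prop:concordance}
The groups $\pi_j(\tDiff(M)/\Diff(M))$ are locally finite for $1\leq j\leq k$.
\end{proposition}

\begin{proof}
We first treat $K$. The theorem of Farrell and Hsiang \cite{FH}, in the form given in \cite[\S1.6]{LR}, concerns closed oriented aspherical manifolds of dimension $n>10$ whose fundamental groups satisfy the Farrell--Jones conjectures. If $n$ is even and the center is trivial, it states that $\pi_j\Diff(K)\tensor\QQ=0$ for $1\leq j\leq(n-7)/3$. By Proposition \ref{prop:surgery}, also $\pi_j\tDiff(K)\tensor\QQ=0$ for $j\geq1$. So $\pi_j(\tDiff(K)/\Diff(K))$ is an abelian torsion group for $2\leq j\leq k$.

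For $j=1$ it is a quotient of the group of components of the concordance space of $K$. The latter is an abelian torsion group by \cite{HW}, because $\pi_2(K)=0$ and the Farrell--Jones conjecture gives $\operatorname{Wh}_2(\Pi)=0$.

The manifolds $K$ and $M$ are related by surgeries along handles of index greater than $\rho$ and at most $m$. Two consecutive manifolds $M',M''$ in this sequence share a codimension zero submanifold $U$, and both inclusions are $\rho$-connected. A $\rho$-connected map induces a $(\rho-2)$-connected map of stable concordance spaces \cite{BLR}, \cite[\S2]{Ha}. Since $n\geq4\rho$, Igusa's theorem \cite{Ig} shows that the concordance spaces are stable in degrees $\leq k+2$. Hatcher's spectral sequence \cite[\S2]{Ha} then gives
$$\pi_j\big(\tDiff(M')/\Diff(M')\big)\cong\pi_j\big(\tDiff_\partial(U)/\Diff_\partial(U)\big)\cong\pi_j\big(\tDiff(M'')/\Diff(M'')\big)$$
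for $j\leq k$. So the groups for $M$ agree with those for $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $B\aut(M)\to B$ was constructed in \S\ref{sec:aut}. By Propositions \ref{prop:surgery} and \ref{prop:concordance}, both maps in \eqref{eq:three} are rational isomorphisms on $\pi_j$ for $2\leq j\leq k$, and have locally finite kernels on $\pi_1$. Local finiteness passes to subgroups and extensions, so all three fundamental groups are locally finite by Proposition \ref{prop:mcg}. They act trivially on the rational homotopy groups in this range by Lemma \ref{lemma:restrict}. Lemma \ref{lemma:homology} now gives the statement about cohomology for all three spaces.
\end{proof}

\end{document}
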